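\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\act}{\Gamma^{\mathsf{act}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\renewcommand{\labelitemi}{---}

\title[Singular continuous spectrum]{Purely singular continuous spectrum for translationally invariant magnetic Laplacians}
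\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of a planar magnetic Laplacian whose field is a non-constant function of one variable has long been expected to be absolutely continuous. We prove that, for a generic smooth field of one variable vanishing at infinity, it is purely singular continuous. For generic bounded vector potentials, we find singular continuous spectrum embedded in the absolutely continuous one.
\end{abstract}

\maketitle

\section{Context and results}

\subsection{Magnetic fields depending on one variable}
This article is about the spectral type of
\[
\LL_a=D_x^2+\big(D_y-a(x)\big)^2\,,\qquad D=-i\partial\,,
\]
where $a$ is a smooth real function. The magnetic field is $b=a'$, and adding a constant to $a$ is a change of gauge. The operator is essentially self-adjoint on $\mathscr C_c^\infty(\R^2)$, see \cite{LS81}. The Fourier transform in $y$ turns it into the direct integral of the operators
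\[
\LL_{a,\xi}=D_x^2+(\xi-a(x))^2\,,\qquad \xi\in\R\,.
\]

\subsection{Context and motivation}
A classical particle drifts along the level lines of a non-constant field. After the work of Iwatsuka \cite{I85}, this led to the conjecture that $\LL_a$ is purely absolutely continuous whenever $b$ is not constant (see \cite[Section 6.5]{CFKS}, and \cite{T16} for this formulation). Two things have to be excluded: eigenvalues and singular continuous spectrum.

Attention has gone to the eigenvalues, for two reasons.
\begin{itemize}
\item If $|a(x)|\to+\infty$ as $|x|\to+\infty$, the fibers have compact resolvent and analytic eigenvalues. There is then no singular continuous spectrum \cite{GN98,FS06}.
\item Integration in $\xi$ usually regularizes the spectral measures, however singular those of the fibers may be. For instance, $D_x^2+D_y^2+V(x)$ is purely absolutely continuous for every bounded $V$.
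\end{itemize}
We show that, without transverse confinement, this regularization can fail at all momenta and all energies, and that such a failure is generic.

\subsection{Relations with earlier work}
Absolute continuity is known for many classes of fields. Let us mention
\begin{itemize}
\item fields with different behaviors at $\pm\infty$, or satisfying a monotonicity type condition \cite{I85,MP97,T16},
\item various local perturbations of a non-zero constant field \cite{EK00,M26},
\item classes of ergodic fields with non-zero mean \cite{LWW06}.
\end{itemize}
The fibers have discrete spectrum in all these cases. Our starting point is the paper of Raymond and Royer \cite{RR19}, in which the fibers may have essential spectrum. They exclude eigenvalues for fields behaving like a power of $x$, and in certain energy ranges for fields of finite flux. As far as we know, no field $b(x)$ producing singular continuous spectrum has been exhibited before.

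Several ingredients below come from elsewhere. The use of Baire's theorem follows Simon \cite{S95}. Making a spectral measure singular by successive remote perturbations goes back to Pearson \cite{P78}. Averaging over a coupling constant is as in \cite{SW86}. The slowly switched gratings of Section \ref{sec.mirrors} are the Bragg mirrors of optics, and the maximization argument of Section \ref{sec.walk} is of a kind familiar in convex integration. The difficulty specific to our problem is that the spectral measures of a continuum of fibers must concentrate on \emph{the same} null set.

\subsection{Main results}
Let $\mathcal B$ be the space of smooth real functions on $\R$ which tend to $0$ at $\pm\infty$ together with all their derivatives. It is a Fr\'echet space for the norms $\|b\|_{m}=\max_{j\leq m}\sup|b^{(j)}|$, and $\mathscr C_c^\infty(\R)$ is dense in it. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

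\begin{theorem}\label{th.main}
For a generic magnetic field $b\in\mathcal B$, the spectrum of $\LL_a$ is $[0,+\infty)$ and it is purely singular continuous.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item In particular, arbitrarily weak and arbitrarily slowly varying fields can destroy the whole absolutely continuous spectrum of the Laplacian while preserving the invariance in $y$.
\item The proof also shows that purely singular continuous spectrum is generic in $\mathscr C^\infty(\R)$ with its usual topology. Indeed, the sets $\mathcal U(f,\delta)$ of Section \ref{sec.proofs} remain open there, and $\mathcal B$ is dense.
\item A generic element of $\mathcal B$ changes sign infinitely often, and we obtain no rate of decay. The question of eigenvalues for confining fields is a separate one, which is not addressed here.
\end{itemize}
\end{remark}

The second result concerns bounded vector potentials. For $A>0$, we set $\mathcal A=\{a : |a|\leq A,\ a'\in\mathcal B\}$. Through $a\mapsto(a(0),a')$, this is a closed subset of $\R\times\mathcal B$.

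\begin{theorem}\label{th.bounded}
Let $A>0$. For a generic $a\in\mathcal A$, the operator $\LL_a$ has no eigenvalue and
\[
\sigma_{\mathsf{ac}}(\LL_a)=[0,+\infty)\,,\qquad \sigma_{\mathsf{sc}}(\LL_a)\supset[0,4A^2]\,.
\]
\end{theorem}

\subsection{Organization of the proofs}
We work with compactly supported fields, whose low energy states lie on analytic dispersion curves. In Section \ref{sec.fiber} we attach to each point of these curves a \emph{current} $J$, which is the slope of the curve divided by the spectral weight. If $J$ is small for most of the weight, the spectral measure is concentrated on a short set of energies.

In Section \ref{sec.mirrors} we build weak fields which reflect the waves in a thin strip of the $(\xi,\lambda)$ plane and let the neighboring ones through. In Section \ref{sec.step} we use them to couple a selected part of the curves to a remote cavity carrying an opposite current. On this part $J$ becomes $-J\cot^2\theta$, with $\theta$ uniformly distributed; elsewhere it is unchanged. Thus $\ln|J|$ performs a symmetric random walk, which we are free to stop. In Section \ref{sec.walk} we stop it when it is very negative. The theorems are deduced in Section \ref{sec.proofs}. A classical adiabatic estimate is proved in the appendix.

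\section{Fibered operators and the current}\label{sec.fiber}

We write $p=(\xi,\lambda)$ and $\Pi(p)=\lambda$. For $f\in L^2(\R^2)$, with partial Fourier transform $f_\xi$, the joint spectral measure $\mm_{a,f}$ of $(D_y,\LL_a)$ is defined by
\[
\int F\dd\mm_{a,f}=\int_\R\langle F(\xi,\LL_{a,\xi})f_\xi,f_\xi\rangle\dd\xi\,.
\]
Its image under $\Pi$ is the spectral measure of $\LL_a$ for $f$. If $a_n\to a$ locally uniformly, then $\LL_{a_n,\xi}\to\LL_{a,\xi}$ on the common core $\mathscr C_c^\infty(\R)$, hence in the strong resolvent sense. By dominated convergence,
\begin{equation}\label{eq.weak}
\int F\dd\mm_{a_n,f}\longrightarrow\int F\dd\mm_{a,f}\qquad\text{for all bounded continuous }F\,.
\end{equation}

Until the end of Section \ref{sec.walk}, $A>0$ is fixed. A smooth function $a$ is \emph{admissible} if $|a|\leq A$ and $a=A$ outside a compact set.

\begin{lemma}\label{lem.bands}
Let $a$ be admissible and non-constant. The eigenvalues of $\LL_{a,\xi}$ are simple, finite in number, and smaller than $(A-\xi)^2=\inf\sigma_{\mathsf{ess}}(\LL_{a,\xi})$. The $j$-th one, $\lambda_j(\xi)$, is defined and analytic on a half-line $(-\infty,\xi_j)$. The zeros of $\lambda_j'$ and of $\lambda_j''-2$ are isolated. In particular, $\LL_a$ has no eigenvalue.
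\end{lemma}

\begin{proof}
We have $\LL_{a,\xi}-(A-\xi)^2=D_x^2+(A-a)(2\xi-A-a)$. This potential is compactly supported and non-decreasing in $\xi$, which gives the first statements. If $u$ is a real eigenfunction, the Feynman--Hellmann formula reads
\begin{equation}\label{eq.FH}
\lambda_j'(\xi)=2(\xi-s)\,,\qquad s=\|u\|^{-2}\int_\R au^2\dd x\in(\min a,A)\,.
\end{equation}
The bounds on $s$ are strict because the zeros of $u$ are isolated.

Since $\lambda_j(\xi)\geq(|\xi|-A)^2$ for $\xi<-A$, the function $\lambda_j$ is not constant. Next, we apply the min-max principle to $\LL_{a,\xi}-\xi^2=D_x^2+a^2-2\xi a$, with test functions supported near a minimum point of $a$. This gives
\[
\limsup_{\xi\to-\infty}|\xi|^{-1}(\lambda_j(\xi)-\xi^2)\leq2\min a\,.
\]
If $\lambda_j''\equiv2$, then $s$ would be constant and this limit would be $2s>2\min a$. We conclude by analyticity.

Finally, a given $\lambda$ is an eigenvalue of $\LL_{a,\xi}$ for at most countably many $\xi$, so it is not an eigenvalue of $\LL_a$.
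\end{proof}

For $a\equiv A$, neither $\LL_a$ nor its fibers have eigenvalues. We set
\[
\Omega=\{(\xi,\lambda) : |\xi|<A,\ 0<\lambda<(A-\xi)^2\}\,,\qquad\kappa(p)=\sqrt{(A-\xi)^2-\lambda}\,.
\]
For $p\in\Omega$ and $a$ admissible, we consider the real solutions of
\begin{equation}\label{eq.ode}
-v''+(\xi-a(x))^2v=\lambda v\,,
\end{equation}
and we write $V=(v,v')$. The coefficients are bounded by $4A^2$, so $|V(x)|\leq C\|v\|_{L^2(\mathcal I)}$ for every interval $\mathcal I\ni x$ of length $1$.

Let $u=u_a(\cdot,p)$ be the solution equal to $e^{\kappa x}$ near $-\infty$. The set $\Gamma_a$ of the $p\in\Omega$ for which $u\in L^2(\R)$ is the intersection of $\Omega$ with finitely many of the graphs of the $\lambda_j$. On $\Gamma_a$ we define the measure $\mu_a$ and the current $J_a$ by
\[
\mathrm d\mu_a=\|u\|^{-2}\dd\xi\,,\qquad J_a(p)=\int_\R2(\xi-a)u^2\dd x=\lambda_j'(\xi)\|u\|^2\,.
\]
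By the spectral theorem,
\begin{equation}\label{eq.expansion}
\mathrm d\mm_{a,f}=|\langle f_\xi,u_a(\cdot,p)\rangle|^2\dd\mu_a\qquad\text{on }\Omega\,.
\end{equation}
Since $|J_a|\dd\mu_a=|\lambda_j'|\dd\xi$, every compact $G\subset\Gamma_a$ satisfies
\begin{equation}\label{eq.length}
|\Pi(G)|\leq\int_G|J_a|\dd\mu_a\,.
\end{equation}

For $a$ admissible, we denote by $\mathcal C(a,R,m,\delta)$ the set of admissible $\tilde a$ such that
\[
\tilde a=a\ \text{ on }(-\infty,R]\,,\qquad\|\tilde a'-a'\|_m<\delta\,.
\]

\begin{lemma}\label{lem.mass}
Let $\varphi\in\mathscr C_c(\Omega)$. As $R\to+\infty$, we have $\int\varphi\dd\mu_{\tilde a}\to\int\varphi\dd\mu_a$ uniformly with respect to $\tilde a\in\mathcal C(a,R,m,\delta)$.
\end{lemma}

\begin{proof}
Take a non-zero $\chi\geq0$ in $\mathscr C_c^\infty(\R)$, supported to the left of $\supp(A-a)$. Let $f_\xi=\mathbf 1_{[-A,A]}(\xi)\chi$. The density in \eqref{eq.expansion} is then a positive continuous function $h$ which does not depend on $\tilde a$. We apply \eqref{eq.weak} to $F=\varphi/h$.
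\end{proof}

\section{Weak magnetic mirrors}\label{sec.mirrors}

We introduce a large parameter $L$, and we set
\[
\e=L^{-5}\,,\qquad n=\lceil e^{\sqrt L}\rceil\,,\qquad E_s(p)=\lambda-(\xi-s)^2\,.
\]
Thus $n$ dominates every power of $L$, while $n=e^{o(L)}$ and $\sqrt n\gg L$.

We fix $s_0\in(-A,A)$ and two smooth functions $\chi_1,\chi_2:[0,1]\to[0,1]$. The first equals $0$ near $0$ and $1$ near $1$. The second vanishes near $0$ and $1$, and equals $1$ on $[\frac14,\frac34]$.

Let $(s,\nu)\in(-A,A)\times(0,+\infty)$ and $P=\pi/\nu$. The \emph{mirror} with parameters $(s,\nu)$ is the piece of vector potential obtained by putting end to end
\begin{align*}
&s_0+(s-s_0)\chi_1(Ax/n)\,,&&0\leq x\leq n/A\,,\\
&s+\e\chi_2\big(x/(4nP)\big)\cos(2\nu x)\,,&&0\leq x\leq4nP\,,
\end{align*}
and the first piece reversed. The parameters will always stay in a compact set independent of $L$. All estimates are uniform on such sets and are meant for $L$ large. A mirror is smooth, equals $s_0$ near its ends, takes values in $(-A,A)$ and has length $\mathscr O(n)$. Each of its derivatives tends uniformly to $0$ as $L\to+\infty$.

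Let $\Delta(\beta)$ be the trace of the transfer matrix of \eqref{eq.ode} over $[0,P]$ when $a=s+\beta\cos(2\nu x)$. We say that the mirror is
\begin{itemize}
\item \emph{opaque} at $p\in\Omega$ if $|\Delta(\e)|\geq2+\e^3$,
\item \emph{transparent} at $p\in\Omega$ if $E_{s_0}(p)\geq\e$, $E_s(p)\geq\e$, and $|\Delta(\beta)|\leq2-\e^3$ for all $\beta\in[0,\e]$.
\end{itemize}

\begin{lemma}\label{lem.mirror}
Let $v$ solve \eqref{eq.ode} along a mirror occupying $[x_-,x_+]$, with center $x_c$.
\begin{enumerate}[\rm (i)]
\item If the mirror is transparent at $p$, then $\mathcal E=E_{s_0}(p)v^2+v'^2$ satisfies
\[
\mathcal E(x_+)=\big(1+\mathscr O(L^C/n)\big)\mathcal E(x_-)\,,\qquad\sup_{[x_-,x_+]}|V|^2\leq L^C\mathcal E(x_-)\,.
\]
\item If it is opaque at $p$, then $|V(x_c)|\leq e^{-\sqrt n}\|v\|_{L^2(x_-,x_+)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we apply Lemma \ref{lem.adiab} with $\eta=\e^3$ to each of the three pieces. For the outer ones we use the period $1/A$. The frozen traces are then $2\cos(\sqrt{E_\sigma(p)}/A)$, with $\sigma$ between $s_0$ and $s$. We have $\e\leq E_\sigma(p)<4A^2$, the lower bound by concavity in $\sigma$.

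For (ii), let $M$ be the transfer matrix over one period in the central part. Since $M^n+M^{-n}=(\tr M^n)\mathrm{Id}$, we have
\[
(\tr M^n)V(x_c)=V(x_c+nP)+V(x_c-nP)\,.
\]
It remains to note that $|\tr M^n|\geq(1+\e^3)^n$ and $n\e^3\gg\sqrt n$.
\end{proof}

When $E_s(p)>0$, we have
\begin{equation}\label{eq.rough}
\Delta(\beta)=2\cos\big(\pi\sqrt{E_s(p)}/\nu\big)+\mathscr O(\beta)\,.
\end{equation}
When $E_s(p)<0$, the same holds with $\cosh(\pi\sqrt{-E_s(p)}/\nu)$ in place of the cosine. The next lemma describes the first resonance.

\begin{lemma}\label{lem.gap}
Let $c>0$. There exists $C_1$ such that the following holds whenever $d=E_s(p)-\nu^2$ satisfies $|d|\leq\nu^2/2$.
\begin{enumerate}[\rm (i)]
\item If $|\xi-s|\geq c$ and $|d|\leq|\xi-s|\e-C_1\e^2$, the mirror is opaque at $p$.
\item If $E_{s_0}(p)\geq\e$ and $|d|\geq3A\e$, it is transparent at $p$.
\item If $E_{s_0}(p)\geq\e$, $|\xi-s|\geq c$ and $|d|\geq|\xi-s|\e+C_1\e^2$, it is transparent at $p$.
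\end{enumerate}
\end{lemma}

\begin{proof}
With $z=\xi-s$, the equation is
\[
v''+\big(\nu^2+d+2z\beta\cos(2\nu x)-\beta^2\cos^2(2\nu x)\big)v=0\,.
\]
In the coordinates $(v,v'/\nu)$, the Duhamel formula shows that the transfer matrix is $-(\mathrm{Id}+Y)$, where
\[
Y=\frac{\pi}{2\nu^2}\begin{pmatrix}0&d-z\beta\\-d-z\beta&0\end{pmatrix}+\mathscr O(d^2+\beta^2)\,.
\]
From $\det(\mathrm{Id}+Y)=1$ we get $\tr Y=-\det Y$. Hence
\begin{equation}\label{eq.trace}
\Delta(\beta)=-2+\frac{\pi^2}{4\nu^4}(d^2-z^2\beta^2)+\mathscr O(|d|^3+\beta^3)\,.
\end{equation}
In case (ii) we have $d^2-z^2\beta^2\geq\frac59d^2$, because $|z|<2A$. We conclude by \eqref{eq.trace} if $|d|$ is below a small constant, and by \eqref{eq.rough} otherwise. In the other cases we may assume that $|d|\leq3A\e$. The remainder in \eqref{eq.trace} is then $\mathscr O(\e^3)$, whereas $|d^2-z^2\e^2|\geq cC_1\e^3$. It suffices to take $C_1$ large.
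\end{proof}

We can now reflect everything which is not close to a given point.

\begin{lemma}\label{lem.screen}
Let $p_0\in\Omega$ with $E_{s_0}(p_0)>0$, and let $F\subset\Omega\setminus\{p_0\}$ be compact. There exist open neighborhoods $Q$ of $p_0$ and $F'$ of $F$, independent of $L$, and a family of $\mathscr O(\e^{-2})$ mirrors with parameters in a fixed compact set, such that all these mirrors are transparent on $Q$ and at least one is opaque at each point of $F'$.
\end{lemma}

\begin{proof}
By compactness, it is enough to treat a neighborhood of one point $q=(\xi,\lambda)$ of $F$. The set of $s\in(-A,A)$ with $E_s(p_0)>0$ is a non-empty open interval. We choose $s$ in it so that
\[
s\neq\xi\,,\qquad E_s(q)\neq0\,,\qquad E_s(p_0)\neq j^2E_s(q)\quad\text{for all integers }j\geq1\,.
\]
Each condition excludes the roots of a non-zero polynomial in $s$ (for $j=1$, because $q\neq p_0$), so this is possible.

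If $E_s(q)<0$, we take the single mirror with $\nu=2\sqrt{E_s(p_0)}$, and we use \eqref{eq.rough} and its hyperbolic version. If $E_s(q)>0$, we take a compact interval around $\sqrt{E_s(q)}$ on which $\sqrt{E_s(p_0)}/\nu$ is never an integer, and we let $\nu$ run through an $\e^2$-net of it. These mirrors are transparent near $p_0$ by \eqref{eq.rough}. At each point near $q$, one of them is opaque by Lemma \ref{lem.gap} (i).
\end{proof}

Resonant tunneling through a mirror will be ruled out by the following estimate.

\begin{lemma}\label{lem.nonres}
Let $K\subset\Omega$ be compact. Let $a$ be admissible and equal to $A$ on $[X,+\infty)$, with $X\geq1$. Let $\mathcal X\subset[0,X)$ be a finite set whose points are at distance at least $1$ from each other. For each $\xi$ there is a set $Z_\xi$ of measure at most $C(\#\mathcal X)^2/n$ with the following property. If $(\xi,\lambda)\in K$, $\lambda\notin Z_\xi$, and $v$ is a solution of \eqref{eq.ode} decaying at $+\infty$, then
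\begin{align}
\|v\|_{L^2(x,x')}&\leq Cn(x'-x)\big(|V(x)|+|V(x')|\big)&&(x,x'\in\mathcal X,\ x<x')\,,\label{eq.nr1}\\
\|v\|_{L^2(x,+\infty)}&\leq CnX|V(x)|&&(x\in\mathcal X)\,.\label{eq.nr2}
\end{align}
The constant $C$ depends only on $A$ and $K$.
\end{lemma}

\begin{proof}
The Dirichlet realization of $\LL_{a,\xi}$ on $(x,x')$ has at most $C(x'-x)$ eigenvalues below $4A^2+1$. We put in $Z_\xi$ the intervals of radius $1/(n(x'-x))$ around them. For $\lambda\notin Z_\xi$, the resolvent has norm at most $n(x'-x)$. We apply this bound to $v-v(x)\chi(\cdot-x)-v(x')\chi(\cdot-x')$, where $\chi\in\mathscr C_c^\infty(-1,1)$ and $\chi(0)=1$. This gives \eqref{eq.nr1}.

By Neumann bracketing at $X$, the Dirichlet realization on $(x,+\infty)$ has at most $CX$ eigenvalues below its essential spectrum $[(A-\xi)^2,+\infty)$. The latter is at distance $\kappa(p)^2\geq c$ from $\lambda$. We obtain \eqref{eq.nr2} in the same way, with the radius $1/(nX)$.
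\end{proof}

\section{Reversing the current on a part of the dispersion curves}\label{sec.step}

In this section we fix $R_0>0$, a function $\varphi\in\mathscr C_c(\Omega,[0,1])$, numbers $0<J_-<J_+<J_*$, and a continuous function $\Phi:\R\to[0,1]$ vanishing outside $(-J_*,J_*)$. We set
\[
\mathcal F(a)=\int\varphi\,\Phi(J_a)\dd\mu_a\,,\qquad\overline\Phi(J)=\frac1\pi\int_0^\pi\Phi(-J\cot^2\theta)\dd\theta\,.
\]

\begin{proposition}\label{prop.step}
Each $p_0\in\Omega$ has an open neighborhood $Q$ with the following property. Let $a$ be admissible and equal to $A$ on $(-\infty,-R_0]$. Let $\varsigma\in\{-1,1\}$ and
\[
G=\{p\in\Gamma_a\cap Q : J_-<\varsigma J_a(p)<J_+\}\,.
\]
Then, for all $R$, $m$ and $\delta>0$, there exists $\tilde a\in\mathcal C(a,R,m,\delta)$ such that
\[
\mathcal F(\tilde a)\geq\mathcal F(a)+\int_G\varphi\,\big(\overline\Phi(J_a)-\Phi(J_a)\big)\dd\mu_a-\delta\,.
\]
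\end{proposition}

It is essential that $Q$ does not depend on $a$. The proof fills the rest of this section. We write $u$ and $J$ for $u_a$ and $J_a$.

\subsection{Choice of the neighborhood}
Let $K\subset\Omega$ be a compact neighborhood of $\supp\varphi\cup\{p_0\}$. For $q=(\xi,\lambda)\in\Gamma_a$, let $s(q)$ be the number in \eqref{eq.FH}. By the Cauchy--Schwarz inequality,
\[
\lambda\|u\|^2=\|u'\|^2+\|(\xi-a)u\|^2\geq\|u'\|^2+(\xi-s(q))^2\|u\|^2\,.
\]
We can therefore define $\nu(q)>0$ by
\[
\nu(q)^2=E_{s(q)}(q)=\lambda-\frac{J(q)^2}{4\|u\|^4}\geq\frac{\|u'\|^2}{\|u\|^2}\,.
\]
On $K$, both $\lambda$ and $\|u'\|$ are bounded below independently of $a$, since $u=e^{\kappa x}$ on $(-\infty,-R_0]$. We use the last equality when $\|u\|$ is large, and the inequality otherwise. This gives $c_0>0$, independent of $a$, such that
\begin{equation}\label{eq.c0}
\nu(q)^2\geq c_0\qquad\text{if }q\in\Gamma_a\cap K\text{ and }|J(q)|\leq J_*\,.
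\end{equation}

Write $p_0=(\xi_0,\lambda_0)$. We choose $s_0\in(-A,A)$ with $\varsigma(s_0-\xi_0)>0$ and $E_{s_0}(p_0)>0$. Let $\mathbb D_r$ be the open disc of center $p_0$ and radius $r$. We take $r$ so small that $\overline{\mathbb D}_{2r}\subset K$ and that, on $\overline{\mathbb D}_{2r}$,
\begin{equation}\label{eq.disc}
E_{s_0}>0\,,\qquad\varsigma(s_0-\xi)>0\,,\qquad\max E_s-\min E_s\leq c_0/2\quad\text{for all }|s|\leq A\,.
\end{equation}
We apply Lemma \ref{lem.screen} with $F=\supp\varphi\setminus\mathbb D_r$. We may assume that $F'\subset K$, that $Q\subset\mathbb D_r$, and that the same $Q$ serves for both signs $\varsigma$. From now on, constants may depend on $a$ and $\delta$, but not on $L$.

\subsection{Choice of the arcs}
We choose finitely many pairwise disjoint compact arcs of $\Gamma_a$, of three kinds:
\begin{itemize}
\item \emph{active} arcs, contained in $G$,
\item \emph{near} arcs, contained in $\mathbb D_r\cap\{|J|<J_*\}$,
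\item \emph{far} arcs, contained in $F'$.
\end{itemize}
Let $\act$ be the union of the active arcs, $\Gamma'$ that of the active and near arcs, and $\Gamma''$ that of all the arcs. The three sets in the list are relatively open in $\Gamma_a$ and cover $\{\varphi\,\Phi(J)>0\}$. Hence we can arrange that $G\setminus\act$ and $\{\varphi\,\Phi(J)>0\}\setminus\Gamma''$ have arbitrarily small $\mu_a$-measure.

By removing small neighborhoods of finitely many points, we can also ensure that
\begin{equation}\label{eq.generic}
\lambda_j'\neq0\,,\quad\lambda_j''\neq2\,,\quad\text{and}\quad q\mapsto(s(q),\nu(q))\text{ is injective}\qquad\text{on }\Gamma'\,.
\end{equation}
For the first two conditions, this follows from Lemma \ref{lem.bands}. Once they hold, $s=\xi-\lambda_j'/2$ is an analytic coordinate on each arc, and $\mathrm d(\nu^2)/\mathrm ds=2(\xi-s)$. Thus the value and the derivative of the function $s\mapsto\nu^2$ determine the point $(\xi,\lambda)$. The analytic functions attached to two disjoint arcs can therefore agree at only finitely many points, which gives the third condition.

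It is now enough to find elements $\tilde a$ of $\mathcal C(a,R,m,\delta)$, depending on $L$, such that
\begin{equation}\label{eq.goal}
\mathcal F(\tilde a)\geq\int_{\act}\varphi\,\overline\Phi(J)\dd\mu_a+\int_{\Gamma''\setminus\act}\varphi\,\Phi(J)\dd\mu_a-o(1)\qquad\text{as }L\to+\infty\,.
\end{equation}

\subsection{The new vector potential}
We may assume that $a=A$ on $[R,+\infty)$. We move the origin to the point $R+1$, without changing the normalization of the solutions $u_a$. Then $a=A$ on $[-1,+\infty)$, and we are free to modify $a$ there. For $q\in\Gamma''$ we have
\[
u(x,q)=w(q)e^{-\kappa(q)x}\quad\text{for }x\geq-1\,,\qquad w(q)\neq0\,.
\]

We fix a \emph{ramp}: a smooth monotone piece going from $A$ down to $s_0$, constant near its ends, whose derivative has norm $\|\cdot\|_m$ less than $\delta$. It does not depend on $L$.

For $p\in\overline{\mathbb D}_{2r}$, let $k=\sqrt{E_{s_0}(p)}$. Consider the solution along the ramp with $V=B(\sin\vartheta,k\cos\vartheta)$ at its right end. At its left end, write $V=\alpha_-(1,-\kappa)+\alpha_+(1,\kappa)$. Since $\alpha_-$ is a non-zero linear form of the data,
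\begin{equation}\label{eq.ramp}
\alpha_-=g(p)B\sin(\vartheta+\vartheta_1(p))\,,\qquad|\alpha_+|\leq C|B|\,,
\end{equation}
where $g$ is smooth and positive and $\vartheta_1(p)\in\R$. For $q=(\xi,\lambda)\in\act$, we set
\begin{equation}\label{eq.ell}
\ell(q)=\frac{J(q)\,g(q)^2}{(s_0-\xi)\,w(q)^2}\,e^{2\kappa(q)L}\,.
\end{equation}
This is positive by \eqref{eq.disc}. It is the length of the cavity that the state $q$ should see.

Let $\mathcal N\subset\Gamma'$ be a set of $\mathscr O(L^3)$ points which meets every subarc of length $L^{-3}$. The \emph{tangent mirror} of $q\in\mathcal N$ is the mirror with parameters $(s(q),\nu(q))$. We list the points $q_1,\dots,q_N$ of $\mathcal N\cap\act$ so that $\ell_i=\ell(q_i)$ is non-decreasing, and we put $\ell_0=0$. A \emph{plateau} is an interval on which the potential equals $s_0$.

We fix a non-zero $\zeta\geq0$ in $\mathscr C_c^\infty(-1,0)$. For $\tau\in[0,L^{-6}]$ and $\omega\in[0,L]$, we define $a_{\tau,\omega}=a-\tau\zeta$ on $(-\infty,0]$. On $[0,+\infty)$, we put end to end
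\begin{enumerate}[\rm (a)]
\item the constant $A$, on $[0,L]$;
\item the ramp;
\item a plateau of length $\omega$;
\item the mirrors of Lemma \ref{lem.screen} and the tangent mirrors of $\mathcal N\setminus\act$, in any order;
\item for $i=1,\dots,N$, a plateau of length $\ell_i-\ell_{i-1}$ followed by the tangent mirror of $q_i$;
\item the reversed ramp, ending at a point $X$, and then the constant $A$.
\end{enumerate}
For $L$ large, $a_{\tau,\omega}$ belongs to the required class $\mathcal C(a,R,m,\delta)$. There are at most $L^C$ mirrors. The parts (a)--(d) have total length $e^{o(L)}$, and $X\leq e^{CL}$.

\subsection{Where the waves are reflected}
For $q=(\xi,\lambda)\in\Gamma''$ and $t\in[0,1]$, we set
\begin{equation}\label{eq.p}
I(q)=2(A-\xi)\int\zeta u^2\dd x>0\,,\qquad p=p(q,t)=\Big(\xi,\ \lambda-L^{-6}t\,\frac{I(q)}{\|u\|^2}\Big)\,.
\end{equation}
We equip the set of triples $(q,t,\omega)$ with the measure $\mathrm d\mathbb M=L^{-1}\dd\mu_a\dd t\dd\omega$. A property holds \emph{typically} if it holds outside a set of $\mathbb M$-measure $o(1)$.

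\begin{lemma}\label{lem.where}
If $q\notin\act$, one of the mirrors in {\rm(d)} is opaque at $p$. If $q\in\act$, there is typically an index $i$ such that the tangent mirror of $q_i$ is opaque at $p$, all the mirrors to its left are transparent at $p$, and
\[
\ell_i=\big(1+\mathscr O(L^{-3/2})\big)\ell(q)\,.
\]
\end{lemma}

\begin{proof}
If $q$ is on a far arc, then $p\in F'$ and Lemma \ref{lem.screen} applies. For $q,q'\in\Gamma'$, set
\[
f_{q'}(q)=E_{s(q')}(q)-\nu(q')^2\,.
\]
For the tangent mirror of $q'$, the number $d$ of Lemma \ref{lem.gap} at the point $p$ is $f_{q'}(q)+\mathscr O(L^{-6})$. It satisfies $|d|\leq\nu(q')^2/2$ by \eqref{eq.c0} and \eqref{eq.disc}.

Along an arc parametrized by $\xi$, we have
\[
f_{q'}'=2(s(q')-s(q))\,,\qquad f_{q'}''=\lambda_j''-2\neq0\,.
\]
If $q$ and $q'$ are on the same arc, $|f_{q'}(q)|$ is thus comparable to $|q-q'|^2$. Moreover, $|\xi-s(q')|\geq c$ when $q'$ is close to $q$, because $\lambda_j'\neq0$. For the point $q'\in\mathcal N$ closest to $q$ we get $d=\mathscr O(L^{-6})=o(\e)$, so its mirror is opaque at $p$. This proves the first statement.

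If $q$ and $q'$ are on different arcs, then $f_{q'}(q)$ and $f_{q'}'(q)$ cannot both vanish, by the injectivity in \eqref{eq.generic}. By compactness, $|f_{q'}|+|f_{q'}'|\geq c$ for such pairs. Since $f'_{q'}$ is monotone on each arc, the points $q$ outside the arc of $q'$ with $|f_{q'}(q)|\leq4A\e$ form a set of length $\mathscr O(\e)$. We discard these sets for all $q'\in\mathcal N$. Their total measure is $\mathscr O(L^3\e)=o(1)$.

Let $q\in\act$ be a remaining point. The mirrors of Lemma \ref{lem.screen} are transparent at $p$, since $p\in Q$. By Lemma \ref{lem.gap} (ii), so is the tangent mirror of $q'$, unless $q'$ is on the arc of $q$ and $|q-q'|\leq C\sqrt\e$. In that case, by Lemma \ref{lem.gap} (i) and (iii), it is either opaque or transparent, except for $t$ in a set of measure $\mathscr O(L^6\e^2)$. The union of these sets has measure $\mathscr O(L^9\e^2)=o(1)$, and we discard it too.

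At least one mirror is opaque. The first mirror which is not transparent is therefore opaque, and it belongs to some $q_i$ with $|q-q_i|\leq CL^{-5/2}$. Finally, $\ln\ell$ is Lipschitz on each active arc, with constant $\mathscr O(L)$.
\end{proof}

\subsection{The current behind the barrier}
Let $v\neq0$ be a solution on $[0,+\infty)$ of \eqref{eq.ode}, for the potential $a_{\tau,\omega}$ and the point $p=p(q,t)$, which decays at $+\infty$. It does not depend on $\tau$. Below, $\kappa$ and $k$ are evaluated at $p$.

\begin{lemma}\label{lem.right}
Typically, $v$ can be normalized so that
\begin{equation}\label{eq.rho}
v=e^{-\kappa x}+\rho e^{\kappa x}\ \text{ on }[0,L]\,,\qquad|\rho|\leq e^{-5\kappa L/4}\,,
\end{equation}
and we then have, with uniform remainders,
\[
\int_L^{+\infty}2(\xi-a_{\tau,\omega})v^2\dd x=
\begin{cases}
o(1)&\text{if }q\notin\act\,,\\[1mm]
-\dfrac{J(q)}{w(q)^2\sin^2\theta}+o(1)&\text{if }q\in\act\,.
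\end{cases}
\]
Here $\theta=\theta_0-k\omega$, and $\theta_0$ depends only on $p$ and $L$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem.nonres} to the set $\mathcal X$ made of $L/2$ and of the left ends and centers of all the mirrors. For each $(\xi,\omega)$, the excluded energies have measure $\mathscr O(L^C/n)=o(L^{-6})$. Hence \eqref{eq.nr1} and \eqref{eq.nr2} hold typically.

Suppose that an opaque mirror with center $x_c$ lies in $[x,+\infty)$, where $x\in\mathcal X$. By Lemma \ref{lem.mirror} (ii) and \eqref{eq.nr2},
\[
|V(x_c)|\leq CnXe^{-\sqrt n}|V(x)|\,,\qquad\|v\|_{L^2(x_c,+\infty)}\leq Cn^2X^2e^{-\sqrt n}|V(x)|\,.
\]
Since $n^2X^2e^{-\sqrt n}\to0$, we deduce from \eqref{eq.nr1} that
\begin{equation}\label{eq.star}
\|v\|_{L^2(x,+\infty)}\leq Cn(x_c-x)|V(x)|\,.
\end{equation}

Assume first that $q\notin\act$. By Lemma \ref{lem.where} and \eqref{eq.star},
\[
\|v\|_{L^2(L/2,+\infty)}\leq e^{o(L)}|V(L/2)|\,.
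\]
Writing $v=\alpha e^{-\kappa x}+\rho e^{\kappa x}$ on $[0,L]$, we get
\[
|\rho|e^{\kappa L}\leq C|V(L)|\leq e^{o(L)}\big(|\alpha|e^{-\kappa L/2}+|\rho|e^{\kappa L/2}\big)\,.
\]
Thus $|\rho|\leq|\alpha|e^{-3\kappa L/2+o(L)}$, and we can take $\alpha=1$. Then $\|v\|_{L^2(L/2,+\infty)}\leq e^{-\kappa L/2+o(L)}$, which settles this case.

Assume now that $q\in\act$. At the right end of the ramp (b), write $V=B(\sin\vartheta,k\cos\vartheta)$. Changing $\omega$ only translates the parts (d)--(f), so $\vartheta+k\omega$ does not depend on $\omega$, modulo $\pi$. We set $\theta=\vartheta+\vartheta_1(p)$. Typically $|\sin\theta|\geq L^{-1/2}$. By \eqref{eq.ramp}, we can then normalize $v$ as in \eqref{eq.rho}, with
\begin{equation}\label{eq.B}
B^2=\frac{e^{-2\kappa L}}{g(p)^2\sin^2\theta}\,,\qquad|\rho|\leq CL^{1/2}e^{-2\kappa L}\,.
\end{equation}

Let $i$ be given by Lemma \ref{lem.where}, and let $x_i$ be the left end of the corresponding mirror. The plateaus to the left of $x_i$ have total length $\ell_i+\omega$. By Lemma \ref{lem.mirror} (i), $v$ is on each of them a sinusoid of frequency $k$ and squared amplitude $B^2(1+\mathscr O(L^C/n))$. On the ramp and on the mirrors to the left of $x_i$, whose total length is at most $L^Cn$, we have $v^2\leq L^CB^2$. By \eqref{eq.star}, $\|v\|^2_{L^2(x_i,+\infty)}\leq Cn^4B^2$. Therefore
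\[
\int_L^{+\infty}2(\xi-a_{\tau,\omega})v^2\dd x=(\xi-s_0)B^2\ell_i\big(1+\mathscr O(L^C/n)\big)+\mathscr O(n^4B^2)\,.
\]
The last term tends to $0$. By \eqref{eq.ell}, \eqref{eq.B}, Lemma \ref{lem.where} and $|p-q|=\mathscr O(L^{-6})$, the first term equals
\[
-\frac{J(q)}{w(q)^2\sin^2\theta}\big(1+\mathscr O(L^{-3/2})\big)\,.
\]
Since $\sin^{-2}\theta\leq L$, the lemma follows.
\end{proof}

\subsection{Matching and averaging}
Let $u_\tau(\cdot,p)$ be the solution for the potential $a-\tau\zeta$ which coincides with $u(\cdot,p)$ on $(-\infty,-1]$. For $(p,\tau)$ near $\Gamma''\times\{0\}$ and $x\geq0$, we can write
\[
u_\tau(x,p)=w(p,\tau)\big(e^{-\kappa x}+\rho_-(p,\tau)e^{\kappa x}\big)\,.
\]
The functions $w$ and $\rho_-$ are smooth and independent of $L$, with $w(q,0)=w(q)$ and $\rho_-(q,0)=0$.

If $u''=Wu$ and a dot denotes the derivative in a parameter, then $(u\dot u'-u'\dot u)'=\dot Wu^2$. Integrating over $\R$, we find at the point $(q,0)$
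\[
2\kappa w^2\,\partial_\lambda\rho_-=-\|u\|^2\,,\qquad2\kappa w^2\,\partial_\tau\rho_-=-I(q)\,.
\]
Take $p=p(q,t)$ and $\rho$ as in \eqref{eq.rho}. By \eqref{eq.p} and the implicit function theorem, the equation $\rho_-(p,\tau)=\rho$ has a solution
\[
\tau=L^{-6}t+\mathscr O(L^{-12})\,,
\]
which typically lies in $[0,L^{-6}]$.

For this $\tau$, the point $p$ belongs to $\Gamma_{a_{\tau,\omega}}$. The eigenfunction is $u_\tau$ on $(-\infty,L]$ and $w(p,\tau)v$ on $[0,+\infty)$. By \eqref{eq.rho}, the half-line $(-\infty,L]$ contributes $J(q)+o(1)$ to its current. With Lemma \ref{lem.right} and $1-\sin^{-2}\theta=-\cot^2\theta$, we obtain, typically,
\begin{equation}\label{eq.newJ}
J_{a_{\tau,\omega}}(p)=\hat J+o(1)\,,\qquad
\hat J=\begin{cases}J(q)&\text{if }q\notin\act\,,\\-J(q)\cot^2(\theta_0-k\omega)&\text{if }q\in\act\,.\end{cases}
\end{equation}

We now average over $\tau$. Fix $\xi$ and $\omega$, and let $\tilde\lambda(\tau)$ be an eigenvalue of the new fiber, with $(\xi,\tilde\lambda)\in K$. Its eigenfunction $\tilde u=u_{a_{\tau,\omega}}$ satisfies
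\[
\|\tilde u\|^2\,\partial_\tau\tilde\lambda=-\tilde I\,,\qquad\tilde I(p,\tau)=\int2(A-\tau\zeta-\xi)\,\zeta\,u_\tau(x,p)^2\dd x>0\,.
\]
Changing the variable from $\tau$ to $\lambda$ on each branch, we get
\[
L^6\int_0^{L^{-6}}\mathcal F(a_{\tau,\omega})\dd\tau=L^6\iint\ \sum_{\substack{\tau\in[0,L^{-6}]\\ p\in\Gamma_{a_{\tau,\omega}}}}\frac{\varphi(p)\,\Phi(J_{a_{\tau,\omega}}(p))}{\tilde I(p,\tau)}\dd\xi\dd\lambda\,.
\]
All the terms are non-negative. We keep only the points $p=p(q,t)$ coming from typical triples and, for each of them, only the value of $\tau$ found above. For $L$ large, the map $(q,t)\mapsto p$ is injective, and $\mathrm d\xi\dd\lambda=L^{-6}I(q)\dd\mu_a(q)\dd t$. Moreover $\tilde I(p,\tau)=I(q)+o(1)$, and $\varphi$ and $\Phi$ are uniformly continuous. Hence, by \eqref{eq.newJ},
\[
L^5\int_0^L\int_0^{L^{-6}}\mathcal F(a_{\tau,\omega})\dd\tau\dd\omega\geq\int\varphi(q)\,\Phi(\hat J)\dd\mathbb M-o(1)\,.
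\]
For $q\in\act$, the frequency $k$ is bounded below, so the mean of $\Phi(\hat J)$ over $\omega\in[0,L]$ is $\overline\Phi(J(q))+\mathscr O(1/L)$. The mean of $\mathcal F(a_{\tau,\omega})$ is thus at least the right-hand side of \eqref{eq.goal}. Consequently \eqref{eq.goal} holds for some $\tilde a=a_{\tau,\omega}$. This proves Proposition \ref{prop.step}.\qed

\section{Making the current small}\label{sec.walk}

\begin{proposition}\label{prop.small}
Let $a$ be admissible and let $K\subset\Omega$ be compact. For all $R$, $m$ and $\delta>0$, there exists $\tilde a\in\mathcal C(a,R,m,\delta)$ such that
\[
\int_K\min(1,|J_{\tilde a}|)\dd\mu_{\tilde a}<\delta\,.
\]
\end{proposition}

\begin{proof}
Take $\varphi\in\mathscr C_c(\Omega,[0,1])$ equal to $1$ on $K$. Set $M=\int\varphi\dd\mu_a$ and $\eta=\delta/6$. By Lemma \ref{lem.mass}, we can increase $R$ so that
\begin{equation}\label{eq.mass}
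\int\varphi\dd\mu_{\tilde a}\leq M+\eta\qquad\text{for all }\tilde a\in\mathcal C:=\mathcal C(a,R,m,\delta)\,.
\end{equation}
All the elements of $\mathcal C$ equal $A$ on a common half-line $(-\infty,-R_0]$.

For $T\geq3$, let $y(J)$ be the point of $[0,1]$ closest to $(T+\ln|J|)/T^2$, with $y(0)=0$. We set
\[
\Phi(J)=(1-y(J))^2\,,\qquad J_-=e^{-T/2}\,,\quad J_+=e^{T^2/2}\,,\quad J_*=e^{T^2}\,.
\]
Let $\theta$ be uniformly distributed on $(0,\pi)$. The random variable $Z=\ln\cot^2\theta$ is symmetric, and
\[
\mathbb P(|Z|>T/2)=\tfrac4\pi\arctan(e^{-T/4})\leq2e^{-T/4}\,.
\]
If $J_-<|J|<J_+$ and $|Z|\leq T/2$, then $\Phi(-Je^Z)=(1-y(J)-Z/T^2)^2$. When we average over the event $|Z|\leq T/2$, the term linear in $Z$ disappears. Hence
\begin{equation}\label{eq.gain}
\overline\Phi(J)-\Phi(J)\geq\gamma:=T^{-4}\,\mathbb E\big(Z^2\mathbf 1_{|Z|\leq1}\big)-2e^{-T/4}\qquad\text{for }J_-<|J|<J_+\,.
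\end{equation}
As $T\to+\infty$, $\Phi$ tends pointwise to $1$. We fix $T$ so large that
\[
\gamma>0\,,\qquad\mathcal F(a)\geq M-\eta\,,\qquad J_-(M+\eta)\leq\eta\,.
\]

We cover $\supp\varphi$ by a finite number $N_0\geq1$ of neighborhoods given by Proposition \ref{prop.step}. They serve for all the elements of $\mathcal C$. By \eqref{eq.mass}, $S=\sup_{\mathcal C}\mathcal F$ is finite. We choose $\tilde a\in\mathcal C$ with
\[
\mathcal F(\tilde a)\geq\max\Big(\mathcal F(a),\ S-\frac{\gamma\eta}{2N_0}\Big)\,.
\]
For $\delta'$ small, $\mathcal C(\tilde a,R,m,\delta')\subset\mathcal C$. We apply Proposition \ref{prop.step} to $\tilde a$ and let $\delta'\to0$. With \eqref{eq.gain}, this gives $\gamma\int_G\varphi\dd\mu_{\tilde a}\leq S-\mathcal F(\tilde a)$ for each of the $2N_0$ sets $G$. Therefore
\[
\int_{\{J_-<|J_{\tilde a}|<J_+\}}\varphi\dd\mu_{\tilde a}\leq\eta\,.
\]
For $|J|\geq J_+$ we have $1-\Phi(J)\geq\frac34$, so that
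\[
\int_{\{|J_{\tilde a}|\geq J_+\}}\varphi\dd\mu_{\tilde a}\leq\frac43\Big(\int\varphi\dd\mu_{\tilde a}-\mathcal F(\tilde a)\Big)\leq3\eta\,.
\]
Finally, the set $\{|J_{\tilde a}|\leq J_-\}$ contributes at most $J_-(M+\eta)\leq\eta$ to the integral in the statement. The total is at most $5\eta<\delta$.
\end{proof}

\begin{corollary}\label{cor.conc}
Let $a$ be admissible, $K\subset\Omega$ compact, and $f\in\mathscr C_c^\infty(\R^2)$. For all $R$, $m$ and $\delta>0$, there exist $\tilde a\in\mathcal C(a,R,m,\delta)$ and an open set $O\subset\R$ such that
\begin{equation}\label{eq.conc}
|O|<\delta\,,\qquad\mm_{\tilde a,f}\big(K\setminus\Pi^{-1}(O)\big)<\delta\,.
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $f$ is supported in $\{x<R\}$. The density in \eqref{eq.expansion} is then the same function of $p$ for $a$ and for $\tilde a$. It is bounded on $K$ by some $C_f\geq1$. We apply Proposition \ref{prop.small} with $\delta/C_f$, and we consider the compact set $G=\{p\in K\cap\Gamma_{\tilde a} : |J_{\tilde a}(p)|\leq1\}$. By \eqref{eq.length}, $\Pi(G)$ is contained in an open set $O$ with $|O|<\delta$. Moreover $\mm_{\tilde a,f}(K\setminus G)\leq C_f\,\mu_{\tilde a}(K\setminus G)<\delta$.
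\end{proof}

\section{Generic singular continuous spectrum}\label{sec.proofs}

We first observe that admissible potentials are dense in $\mathcal A$. Indeed, let $\chi\in\mathscr C_c^\infty(\R,[0,1])$ equal $1$ on $[-1,1]$. For $a\in\mathcal A$, the function
\begin{equation}\label{eq.cutoff}
A+\chi(x/R)\big(a(x)-A\big)
\end{equation}
is admissible, coincides with $a$ on $[-R,R]$, and its derivative tends to $a'$ in $\mathcal B$ as $R\to+\infty$.

\begin{proof}[Proof of Theorem \ref{th.main}]
We use the gauge $a(0)=0$. For $f\in\mathscr C_c^\infty(\R^2)$ and $\delta>0$, let $\mathcal U(f,\delta)$ be the set of $b\in\mathcal B$ for which the spectral measure of $f$
\begin{itemize}
\item has no atom of mass $\delta$ or more,
\item gives mass less than $\delta$ to the complement of some open set of Lebesgue measure less than $\delta$.
\end{itemize}
The mass of the largest atom and the mass of a closed set are upper semicontinuous under weak convergence. By \eqref{eq.weak}, $\mathcal U(f,\delta)$ is open.

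To prove that it is dense, it suffices to approximate a compactly supported field $b_1=a_1'$. The operator $\LL_{a_1}$ is non-negative and injective, so $\mm_{a_1,f}$ is carried by $\R\times(0,+\infty)$. We choose a compact rectangle $K$ in this half-plane such that the complement of its interior has mass less than $\delta/2$. By \eqref{eq.weak}, there exists $R$ such that
\begin{equation}\label{eq.tail}
\mm_{a,f}(\R^2\setminus K)<\delta/2\qquad\text{whenever }a=a_1\text{ on }[-R,R]\,.
\end{equation}
We now choose $A$ so large that $|a_1|\leq A$ and $K\subset\Omega$. We approximate $a_1$ by an admissible potential as in \eqref{eq.cutoff}, and we apply Corollary \ref{cor.conc} with an arbitrary $m$ and an arbitrarily small parameter below $\delta/2$. The resulting field $\tilde a'$ is as close to $b_1$ as we wish. It satisfies the first condition by Lemma \ref{lem.bands}, and the second by \eqref{eq.conc} and \eqref{eq.tail}.

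Let $(f_i)$ be a sequence in $\mathscr C_c^\infty(\R^2)$ which is dense in $L^2(\R^2)$. By Baire's theorem, $\bigcap_{i,j}\mathcal U(f_i,1/j)$ is a dense $G_\delta$ set. For $b$ in this set, all the $f_i$ lie in the singular continuous subspace. This subspace is closed, so it is $L^2(\R^2)$.

Finally, $\sigma(\LL_a)=[0,+\infty)$ for every $b\in\mathcal B$. Indeed, there are arbitrarily large squares on which $a$ is arbitrarily close to some constant $s$. Cutting off $e^{i(\sqrt\lambda x+sy)}$ to these squares gives a Weyl sequence for any $\lambda\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.bounded}]
Here $A$ is fixed. Given $f$, $\delta$ and a compact $K\subset\Omega$, consider the potentials in $\mathcal A$ which satisfy \eqref{eq.conc} for some open $O$, and for which the spectral measure of $f$ has no atom of mass $\delta$ or more. They form an open set by \eqref{eq.weak}. This set is dense by \eqref{eq.cutoff}, Corollary \ref{cor.conc} and Lemma \ref{lem.bands}. Taking a countable intersection, we see that generically $\LL_a$ has no eigenvalue and is purely singular continuous on the range of $\mathbf 1_\Omega(D_y,\LL_a)$.

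On the other hand, for every $a\in\mathcal A$, the operator is absolutely continuous on the range of $\mathbf 1_{(A,+\infty)}(D_y)$. To see this, let $\psi\in L^2(\R)$ and $\operatorname{Im}z>0$. For $\operatorname{Re}\xi>A$ and $\operatorname{Im}\xi\leq0$, we have
\[
\operatorname{Im}(\LL_{a,\xi}-z)=2\operatorname{Im}\xi\,(\operatorname{Re}\xi-a)-\operatorname{Im}z\leq-\operatorname{Im}z\,.
\]
Thus $h(\xi)=\operatorname{Im}\langle(\LL_{a,\xi}-z)^{-1}\psi,\psi\rangle$ is non-negative and harmonic in this quadrant, it is continuous up to $(A,+\infty)$, and $h(A+1-i)\leq\|\psi\|^2/2$. Comparison with the Poisson integral gives $\int_{\mathcal I}h\dd\xi\leq C_{\mathcal I}\|\psi\|^2$ for each compact interval $\mathcal I\subset(A,+\infty)$, uniformly in $z$. The spectral measure of the vector $f_\xi=\mathbf 1_{\mathcal I}(\xi)\psi$ therefore has a bounded density. Such vectors are total in the range under consideration.

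It remains to locate the two components. Generically, for each $s\in[-A,A]$, there are arbitrarily long intervals on which $a$ is arbitrarily close to $s$. Indeed, this is a countable family of open conditions, and they are dense because a slow excursion to $s$ can be appended to any admissible potential. The Weyl sequences built from $e^{i(\sqrt{E_s(p)}x+\xi y)}$ then show that the joint spectrum of $(D_y,\LL_a)$ contains every $p$ with $\lambda\geq\operatorname{dist}(\xi,[-A,A])^2$. In particular it contains the open sets $\Omega$ and $\{\xi>A,\ \lambda>(\xi-A)^2\}$. Their images under $\Pi$ are $(0,4A^2)$ and $(0,+\infty)$, and the theorem follows.
\end{proof}

\appendix
\section{}

The next lemma is the classical adiabatic invariance of the action. We include a proof because we need a remainder which is polynomial in the distance to the band edges.

\begin{lemma}\label{lem.adiab}
Let $W(x,t)$ be smooth, real and $P$-periodic in $x$. Assume that $W=-k_0^2$ for $t\leq0$ and $W=-k_1^2$ for $t\geq1$, with $k_0,k_1>0$. Assume also that, for some $\eta\in(0,\frac12]$ and all $t$, the transfer matrix $M(t)$ of $v''=W(\cdot,t)v$ over $[0,P]$ satisfies $|\tr M(t)|\leq2-\eta$. There exists $C$, depending only on upper bounds for $P$ and for $|\partial_t^jW|$, $j\leq2$, such that for every integer $n\geq\eta^{-C}$ the real solutions of $v''=W(x,x/(nP))v$ satisfy $|V|\leq\eta^{-C}|V(0)|$ on $[0,nP]$ and
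\[
\big(k_1v^2+k_1^{-1}v'^2\big)(nP)=\big(1+\mathscr O(\eta^{-C}/n)\big)\big(k_0v^2+k_0^{-1}v'^2\big)(0)\,.
\]
\end{lemma}

\begin{proof}
In this proof, the constants in $\mathscr O$ are bounded by a power of $1/\eta$. Let $M_n(t)$ be the transfer matrix over $[0,P]$ for the coefficient $W(x,t+x/(nP))$. Then
\[
V((j+1)P)=M_n(j/n)V(jP)\,,\qquad M_n=M+\mathscr O(1/n)\,,
\]
and $M_n$ has two bounded derivatives. In particular $|\tr M_n|\leq2-\eta/2$.

We write $M_n=SR_\vartheta S^{-1}$, where $R_\vartheta$ is the rotation of angle $\vartheta(t)$ and $S(t)$ is positive definite with determinant $1$. The matrix $S$ is determined by
\begin{equation}\label{eq.form}
|S^{-1}V|^2=\frac{|\det(V,M_nV)|}{\sqrt{1-(\tr M_n)^2/4}}\,.
\end{equation}
Hence $S^{\pm1}$, $e^{i\vartheta}$, $1/\sin\vartheta$ and their first two derivatives are $\mathscr O(1)$.

We identify $\R^2$ with $\mathbb C$ and set $z_j=S(j/n)^{-1}V(jP)=|z_j|e^{i\psi_j}$ and $\vartheta_j=\vartheta(j/n)$. Then
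\[
z_{j+1}=\Big(\mathrm{Id}-\tfrac1n(S^{-1}S')(j/n)+\mathscr O(n^{-2})\Big)e^{i\vartheta_j}z_j\,.
\]
Since $S^{-1}S'$ has zero trace, it follows that
\[
\ln\frac{|z_{j+1}|}{|z_j|}=\frac1n\operatorname{Re}\big(\beta(j/n)e^{2i\psi_j}\big)+\mathscr O(n^{-2})\,,\qquad
e^{2i\psi_j}=\frac{e^{2i\psi_{j+1}}-e^{2i\psi_j}}{e^{2i\vartheta_j}-1}+\mathscr O(1/n)\,,
\]
for a complex function $\beta$ with $\beta,\beta'=\mathscr O(1)$. We insert the second identity into the first and sum by parts. This gives $\ln(|z_j|/|z_0|)=\mathscr O(1/n)$ for all $j\leq n$, and in particular the bound on $V$.

Finally, for $t\in\{0,1\}$, the right-hand side of \eqref{eq.form} computed with $M(t)$ is $k_tv^2+k_t^{-1}v'^2$. Replacing $M$ by $M_n$ multiplies it by $1+\mathscr O(1/n)$.
\end{proof}

\end{document}
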